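\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Aff{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\K{{\mathbb K}}
\newcommand\N{{\mathbb N}}
\newcommand\PP{{\mathbb P}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\UU{{\mathcal U}}
\newcommand\prob{{\mathsf P}}
\newcommand\eps\varepsilon
\newcommand\Pic{{\mathrm{Pic}}}
\renewcommand\labelenumi{(\roman{enumi})}

\title{Rational points on random curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We deduce from the weak Bombieri--Lang conjecture, a proof of which has recently been made public, that in any family of curves of genus at least~$2$ parametrized by a projective space over a number field, 100\% of the members have no rational points besides those coming from the generic curve. This gives the conjecture of Poonen and Voloch for plane curves of every degree $d\ge4$, and the density-one conjectures for hyperelliptic curves of every genus $g\ge 2$. Our estimates save a power of the height, and the exponent is optimal for plane curves and for hyperelliptic curves of even degree. No bound for the heights of the points is used.
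\medskip

AMS 2020 Mathematics Subject Classification 11G30 (primary), 11G35, 14G05, 14E30 (secondary).
\end{abstract}

\section{Introduction}

For $d\ge4$ and $H\ge1$, let $\prob_d(H)$ be the proportion, among the ternary forms of degree~$d$ with integer coefficients in $[-H,H]$, of those having a zero in $\PP^2(\Q)$. For $g\ge2$, let $\prob_g^{\mathrm{even}}(H)$ be the proportion, among the separable binary forms~$Q$ of degree $2g+2$ with integer coefficients in the same range, of those for which the curve $y^2=Q(x,z)$ has a rational point. Finally, let $\prob_g^{\mathrm{odd}}(H)$ be the proportion, among the smooth curves
\begin{equation}
\label{eodd}
y^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}\qquad (a_j\in\Z,\ |a_j|\le H^j),
\end{equation}
of those having a rational point other than~$\infty$. All three are expected to tend to~$0$ as~$H$ grows. For the first this is a conjecture of Poonen and Voloch~\cite{PV04}. For the second see Granville~\cite{Gr07} and Stoll~\cite{St09}, and for the third see Bhargava and Gross~\cite{BG12} and Poonen and Stoll~\cite{PS14}.

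The strongest published results come from averages of Selmer groups. Building on~\cite{BG12}, Poonen and Stoll~\cite{PS14} proved that $\limsup\prob_g^{\mathrm{odd}}(H)$ is less than~$1$ for $g\ge3$, and that it decays exponentially with~$g$. Shankar and Wang~\cite{SW18} treated monic polynomials of even degree, and Bhargava~\cite{Bh13} showed that $\limsup\prob_g^{\mathrm{even}}(H)=o(2^{-g})$. These methods do not give the limit~$0$ for any fixed genus. The other half of the Poonen--Voloch conjecture, which concerns Fano hypersurfaces, was proved by Browning, Le Boudec and Sawin~\cite{BLS23}, cubic surfaces excepted.

In this article we show that the three conjectures follow from the qualitative statement below, known as the weak Bombieri--Lang conjecture.

\begin{theorem}[OpenAI~\cite{Op26}]
\label{tbl}
Let~$V$ be a geometrically integral projective variety of general type and of positive dimension over a number field~$k$. Then $V(k)$ is not Zariski dense in~$V$.
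\end{theorem}

The preprint~\cite{Op26} is very recent. We use its result as a black box, in the form recorded in \cite[Corollary~2.2]{RD26}, and we have not checked its proof. Another proof has been announced by Alp\"oge and a collaborator, see \cite[Section~1.4]{Tu26}. \emph{All the arithmetic results of this article depend on Theorem~\ref{tbl}.} It is invoked once, in Proposition~\ref{pdense}, and our other tools are well established.

\begin{theorem}
\label{tmain}
Let $d\ge4$, $g\ge2$ and $\eps>0$. There exists $\delta=\delta(g)>0$ such that, as $H\to\infty$,
$$
H^{-1}\ll\prob_d(H)\ll H^{-1+\eps},\qquad
H^{-1/2}\ll\prob_g^{\mathrm{even}}(H)\ll H^{-1/2+\eps},\qquad
\prob_g^{\mathrm{odd}}(H)\ll H^{-\delta}.
$$
\end{theorem}

Behind this lies a version of Hilbert's irreducibility theorem in which the fibres may have positive dimension. Let~$k$ be a number field of degree~$\nu$. Fix a $\Z$-basis of its ring of integers, and let $\OO(H)$ be the set of integers of~$k$ whose coordinates in this basis lie in $[-H,H]$. A \textsl{cube of size~$H$} is a set $c+\OO(H)^n$ with $c\in k^n$. We view it inside $\Aff^n(k)\subset\PP^n(k)$.

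Let~$X$ be a quasi-projective $k$-scheme and $\pi:X\to\PP^n$ a morphism, where $n\ge1$. Write~$F$ for the function field of~$\PP^n$ and~$X_F$ for the generic fibre. We call~$X_F$ \textsl{hyperbolic} if, for every algebraically closed field $\Omega\supset F$, all the subvarieties of~$X_\Omega$ are of general type. A curve of genus at least~$2$ is hyperbolic. A point $x\in X(k)$ is \textsl{trivial} if $x=s(\pi(x))$ for some rational section $s\in X_F(F)$ which is regular at $\pi(x)$. We denote by $\EE\subset\PP^n(k)$ the image of the set of non-trivial points.

\begin{theorem}
\label{tfam}
Assume that~$X_F$ is hyperbolic.
\begin{enumerate}
\item For every $\eps>0$, the set~$\EE$ has $O(H^{\nu n+\eps})$ points of absolute multiplicative height at most~$H$.
\item There exists $\delta>0$ such that every cube of size $H\ge1$ contains $O(H^{\nu n-\delta})$ points of~$\EE$, uniformly in the position of the cube.
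\end{enumerate}
\end{theorem}

For comparison, $\PP^n(k)$ has about $H^{\nu(n+1)}$ points of height at most~$H$, and a cube has about $H^{\nu n}$ points. Plane curves show that the exponent in~(i) cannot be lowered.

The obvious approach would be to bound the height of a point in terms of the height of its fibre, and then to count. Granville~\cite{Gr07} does this for quadratic twists, assuming the $abc$ conjecture. Theorem~\ref{tbl} says nothing about heights, and we work with the parameters alone. If~$\EE$ is large, then many $m$-tuples of its elements give the same values to~$r$ fixed linear forms. When $r/m$ exceeds a certain threshold, the corresponding tuples of points lie on a variety of general type, which cannot hold so many of them. Finally, the minimal model program shows that the threshold is small enough for this to be useful.

Each of these steps has predecessors. That non-density implies uniform bounds was discovered by Caporaso, Harris and Mazur~\cite{CHM97}, and extended to higher dimension by Abramovich and Voloch~\cite{AV96,Ab97}. Additive patterns in the exceptional set occur already in Hilbert's proof of his theorem. The closest earlier work is~\cite{EG26}, on Galois groups of polynomials. There points are counted by slicing with integral linear forms until the slices are of general type, the number of forms being governed by a Fujita invariant. Our Theorem~\ref{tcount} is a form of this principle in which only the image of a point in the base is required to be small.

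We mention three further consequences. A positive proportion of the plane curves, and of the curves $y^2=Q(x,z)$, have points over every completion of~$\Q$ \cite{PV04,PS99}. Hence Theorem~\ref{tmain} gives the following.

\begin{corollary}
For every $d\ge4$, 100\% of the everywhere locally soluble plane curves of degree~$d$ over~$\Q$ fail the Hasse principle. The same holds for the curves $y^2=Q(x,z)$ of any fixed genus $g\ge2$.
\end{corollary}

The second concerns algebraic points of small degree, which were studied for the curves~\eqref{eodd} by Gunther and Morrow~\cite{GM17}.

\begin{corollary}
\label{clow}
\begin{enumerate}
\item For $d\ge5$, the proportion of ternary forms of degree~$d$ with coefficients in $[-H,H]$ which have a zero of degree less than~$d$ over~$\Q$ is $O(H^{-1+\eps})$.
\item For $g\ge2$ there exists $\delta>0$ such that, on all but a proportion $O(H^{-\delta})$ of the curves~\eqref{eodd}, every closed point of degree less than~$g$ is either~$\infty$ or the inverse image of a closed point of the $x$-line.
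\end{enumerate}
\end{corollary}

The third is the Poonen--Voloch conjecture in a range of higher dimensions.

\begin{corollary}
\label{chyp}
Assume that $q\ge2$ and $d\ge2q$, or that $q\ge6$ and $d\ge2q-2$. Then the proportion of forms of degree~$d$ in $q+1$ variables with coefficients in $[-H,H]$ which have a zero in $\PP^q(\Q)$ is $H^{-1+o(1)}$.
\end{corollary}

\paragraph{Plan of the article}
In Section~\ref{sunif} we derive from Theorem~\ref{tbl} the uniform statement that we need, and in Section~\ref{scount} we turn it into a counting result. Section~\ref{sgap} is purely geometric. Theorem~\ref{tfam} is proved in Section~\ref{sfam}, and the particular families are treated in Section~\ref{sex}.

\paragraph{Convention}
All fields have characteristic~$0$, and varieties are integral. The terms ``general type'', ``big'' and ``pseudo-effective'' refer to an algebraic closure of the ground field, and a point counts as a variety of general type. A dominant morphism \textsl{has fibres of general type} if every irreducible component of its geometric generic fibre is of general type. Given a surjective morphism $f:Z\to\PP^n$, we write~$L_Z$ for the pull-back of the hyperplane at infinity, and~$D_Z$ for the reduced divisor with the same support. Implied constants may depend on~$k$, on the family and on~$\eps$.

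\section{Uniform bounds in the fibres}
\label{sunif}

We shall meet auxiliary varieties whose degrees are bounded but whose coefficients are not, and an ultrapower is a convenient way to handle them. Fix a non-principal ultrafilter~$\UU$ on~$\N$, and put $\K=k^\N/\UU$. We use two standard facts~\cite{CK90}. The first is \L o\'s's theorem. In particular, a $k$-scheme of finite type which has a $\K$-point has a $k$-point. The second is countable saturation: a countable system of constructible conditions over~$\K$, in countably many unknowns, has a solution as soon as all its finite subsystems do.

The aim of this section is the following variant of the results of~\cite{AV96}.

\begin{theorem}
\label{tunif}
Let~$Y$ be a geometrically integral $\K$-variety, and let $\Phi:Y\to\Aff^r$ be a dominant morphism with fibres of general type. Then there exist a dense open set $U\subset Y$ and an integer~$c$ such that $\Phi:U(\K)\to\K^r$ is at most $c$-to-one.
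\end{theorem}

\subsection{Non-density over the ultrapower}

Recall Abramovich's theorem \cite[Theorem~0.1]{Ab97}: if $\mathcal V\to T$ is a smooth projective family of positive-dimensional varieties of general type over an irreducible base, then some fibre power $\mathcal V^m_T$ admits a dominant rational map to a positive-dimensional variety of general type. If the family is defined over a number field, then by specialization the map may be taken over a number field too.

\begin{proposition}
\label{pdense}
Let~$V$ be a geometrically integral $\K$-variety of general type and of positive dimension. Then $V(\K)$ is not Zariski dense.
\end{proposition}

\begin{proof}
We may assume~$V$ smooth and projective. There exist a finitely generated smooth $k$-algebra $R\subset\K$ and a smooth projective family $\mathcal V\to T=\mathrm{Spec}\,R$, with geometrically integral fibres of general type, such that $V=\mathcal V\otimes_R\K$.

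Suppose that $V(\K)$ is dense. Let $m\ge1$, and let~$U$ be a non-empty open subset of the variety~$\mathcal V_T^m$. It meets the generic fibre over~$T$, so $U\otimes_R\K$ is a non-empty open subset of~$V^m$. Hence~$U$ has a $\K$-point, and therefore a $k$-point. Thus the $k$-points of $\mathcal V_T^m$ are dense for every~$m$, and in particular~$T$ is geometrically irreducible. Abramovich's theorem now contradicts Theorem~\ref{tbl}.
\end{proof}

\subsection{Subvarieties through a generic point}

The next lemma is well known, and we recall the argument.

\begin{lemma}
\label{lsub}
Let $k_1\subset\Omega$ be algebraically closed fields, and~$V$ a variety of general type over~$k_1$. Let $\Gamma\subset V_\Omega$ be a subvariety which lies in no proper closed subset defined over~$k_1$. Then~$\Gamma$ is of general type.
\end{lemma}

\begin{proof}
We may assume~$V$ smooth and projective. Spread out a resolution $\Gamma'\to\Gamma$ to a smooth projective family $\mathcal G\to T$ over a smooth $k_1$-variety with $k_1(T)\subset\Omega$, together with a morphism $e:\mathcal G\to V$. By hypothesis~$e$ is dominant. So at the generic point of~$\Gamma'$ its differential is surjective, and is injective on~$T_{\Gamma'}$.

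The quotient $T_{\mathcal G}|_{\Gamma'}/T_{\Gamma'}$ is a trivial bundle. Let $\mathcal F\subset T_{\mathcal G}|_{\Gamma'}$ be the inverse image of a general constant subspace of dimension $\dim V-\dim\Gamma$. Then $\det\mathcal F=\OO(-K_{\Gamma'})$, and $\mathcal F\to e^*T_V$ is generically an isomorphism. Taking determinants, we see that $K_{\Gamma'}-e^*K_V$ is effective. Now~$K_V$ is $\Q$-linearly equivalent over~$k_1$ to the sum of an ample divisor and an effective one, and the latter does not contain~$\Gamma$. Hence $e^*K_V$ is big on~$\Gamma'$, and so is~$K_{\Gamma'}$.
\end{proof}

\subsection{Proof of Theorem~\ref{tunif}}

Let $k_0\subset\K$ be a countable field of definition for~$Y$ and~$\Phi$. Call $y\in Y(\K)$ \textsl{generic} if it lies in each of the countably many dense open sets defined over~$k_0$. If the theorem is false, then each of these open sets contains arbitrarily many $\K$-points with a common image. By saturation, there is an infinite set~$G$ of generic points with a common image $w\in\K^r$.

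Let~$\Gamma$ be a positive-dimensional component of the Zariski closure of~$G$. Its $\K$-points are dense, so it is geometrically integral. The coordinates of~$w$ are algebraically independent over~$k_0$. Hence, over the algebraic closure~$k_1$ of $k_0(w)$, the components of $\Phi^{-1}(w)$ are of general type and of dimension $\dim Y-r$. One of them, say~$V$, contains~$\Gamma$.

A point of $G\cap\Gamma$ has transcendence degree $\dim Y-r$ over~$k_1$, so it lies in no proper closed subset of~$V$ defined over~$k_1$. By Lemma~\ref{lsub}, the variety~$\Gamma$ is of general type. This contradicts Proposition~\ref{pdense}.\qed

\section{An upper bound for the number of points}
\label{scount}

Fix a sequence $H_i\to\infty$. From now on limits are taken along~$\UU$. A $\K$-variety~$Y$ is given by finitely many polynomials. Representing their coefficients by sequences, we obtain $k$-schemes~$Y_i$ with $Y(\K)=\prod Y_i(k)/\UU$. A subset of $Y(\K)$ is \textsl{hyperfinite} if it has the form $S=\prod S_i/\UU$ with each~$S_i$ finite. Products of such sets, their images under morphisms and their intersections with constructible sets are computed term by term. We put
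$$
\sigma(S)=\lim\frac{\log|S_i|}{\nu\log H_i}.
$$
This is the coarse dimension of Hrushovski~\cite{Hr13}.

A hyperfinite subset~$S'$ of~$S$ is \textsl{negligible} if $\lim|S'_i|/|S_i|=0$. A non-empty hyperfinite set $S\subset Y(\K)$ is \textsl{diffuse in~$Y$} if its intersection with every proper closed subset of~$Y$ is negligible. A diffuse set is Zariski dense, and after removing a negligible part we may transport it to any birational model of~$Y$.

A hyperfinite set $T\subset\K^n$ is \textsl{moderate} if~$T_i$ lies in a cube of size $H_i^{1+o(1)}$. Products of moderate sets are moderate, and so are their images under linear maps with coefficients in~$\Z$. A moderate set $T\subset\K^n$ satisfies $\sigma(T)\le n$. Moreover,
\begin{equation}
\label{esz}
\sigma(T)\le n-1\quad\text{if~$T$ is moderate and not Zariski dense in~$\Aff^n$},
\end{equation}
because a non-zero polynomial of degree~$e$ has at most $eM^{n-1}$ zeros in a product of~$n$ sets of cardinality~$M$.

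\begin{theorem}
\label{tcount}
Let~$Z$ be a smooth projective geometrically integral $\K$-variety, and $f:Z\to\PP^n$ a surjective morphism with fibres of general type. Assume that~$D_Z$ has simple normal crossings, and that $K_Z+D_Z+\theta L_Z$ is pseudo-effective for some $\theta\ge0$. If~$S$ is diffuse in~$Z$ and $f(S)$ is a moderate subset of~$\K^n$, then $\sigma(S)\le\theta$.
\end{theorem}

\subsection{Diffuse sets}

\begin{lemma}
\label{lexist}
Let~$S$ be a non-empty hyperfinite set of points of a quasi-projective $\K$-scheme. Then there is a geometrically integral closed subvariety~$Z$ such that $S\cap Z$ is diffuse in~$Z$ and $\sigma(S\cap Z)=\sigma(S)$.
\end{lemma}

\begin{proof}
Take~$Z$ minimal among the closed subsets which meet~$S$ in a non-negligible set. Then~$Z$ is irreducible, $S\cap Z$ is diffuse in~$Z$, and $\sigma(S\cap Z)=\sigma(S)$. Since $Z(\K)$ is dense, $Z$ is geometrically integral.
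\end{proof}

\begin{lemma}
\label{lfub}
Let $p:Y\to Z$ be a smooth morphism of $\K$-varieties with geometrically integral fibres, and let~$S$ be diffuse in~$Z$. Let $S'\subset Y(\K)$ be a hyperfinite set with image~$S$, such that for each~$i$ all the fibres of $S'_i\to S_i$ have the same cardinality. If $S'\cap Y_z$ is diffuse in~$Y_z$ for every $z\in S$, then~$S'$ is diffuse in~$Y$.
\end{lemma}

\begin{proof}
Let $W\subsetneq Y$ be closed. The set $U=p(Y\smallsetminus W)$ is open and dense, so the points of~$S'$ which do not lie above~$U$ form a negligible set. For each~$i$, choose $z_i\in S_i\cap U_i$ above which~$S'_i$ has the largest proportion of points in~$W_i$. At the point $z=(z_i)$ we have $W\cap Y_z\ne Y_z$, so this largest proportion tends to~$0$.
\end{proof}

In particular, if~$S$ is diffuse in a smooth variety~$Z$, then~$S^m$ is diffuse in~$Z^m$.

\subsection{Proof of Theorem~\ref{tcount}}

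Let $m\ge1$ and $Y=(Z\smallsetminus D_Z)^m$. The morphism $Y\to\Aff^{nm}$ is proper and has fibres of general type. Choose a smooth projective compactification~$J$ of~$Y$ to which both this morphism and the projections extend, as $\psi:J\to\PP^{nm}$ and $p_1,\dots,p_m:J\to Z$. By properness, $J\smallsetminus Y$ is the support of~$L_J$.

The multiplicity of~$L_J$ along a prime divisor is the largest order of pole of the~$nm$ affine coordinates. The multiplicity of $p_j^*L_Z$ is the same maximum, taken over~$n$ of them only. Hence
$$
L_J\ge D_J,\qquad L_J\ge p_j^*L_Z\quad(1\le j\le m).
$$
The boundary of~$Y$ in~$Z^m$ has simple normal crossings, so the logarithmic ramification formula shows that $K_J+D_J-\sum_jp_j^*(K_Z+D_Z)$ is effective. It follows that
$$
K_J+(\theta m+1)L_J-\sum_{j=1}^mp_j^*(K_Z+D_Z+\theta L_Z)
$$
is effective. Thus $K_J+(\theta m+1)L_J$ is pseudo-effective.

On the other hand, $K_J+bL_J$ is big for large~$b$. Indeed, let~$A$ be ample on~$J$. Since~$K_J$ is big on the generic fibre of~$\psi$, the sheaf $\psi_*\OO(eK_J-A)$ is non-zero for some $e\ge1$, and a suitable twist of it has a non-zero section. Taking convex combinations, we conclude that
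\begin{equation}
\label{ebig}
K_J+rL_J\ \text{ is big for }\ r=\lfloor\theta m\rfloor+2.
\end{equation}

Suppose first that $r<nm$. Write the divisor in~\eqref{ebig} as the sum of an ample $\Q$-divisor and an effective one~$E$. By Bertini's theorem, the inverse image~$V$ under~$\psi$ of a general linear subspace of codimension~$r$ is smooth of codimension~$r$, and has no component inside~$E$. By adjunction $K_V=(K_J+rL_J)|_V$, so all the components of~$V$ are of general type. Since integer matrices are Zariski dense, there is a surjective linear map $\lambda:\Aff^{nm}\to\Aff^r$ with coefficients in~$\Z$ such that $\Phi=\lambda\circ\psi:Y\to\Aff^r$ has fibres of general type. If $r\ge nm$, we simply take $\Phi=\psi|_Y$.

Let~$U$ and~$c$ be given by Theorem~\ref{tunif}. The set~$S^m$ is diffuse in~$Y$, so $\sigma(S^m\cap U)=m\sigma(S)$. The map~$\Phi$ is at most $c$-to-one on $S^m\cap U$, and sends it to a moderate subset of an affine space of dimension at most~$r$. Therefore
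$$
m\sigma(S)\le r\le\theta m+2.
$$
It remains to let~$m$ tend to infinity.\qed

\section{Positivity of the adjoint divisor}
\label{sgap}

To apply Theorem~\ref{tcount} we need a good value of~$\theta$. It is supplied by the following result. For generically finite morphisms it is a familiar fact of Fujita's adjunction theory.

\begin{theorem}
\label{tgap}
Let~$Z$ be a smooth complex projective variety, and $f:Z\to\PP^n$ a surjective morphism with fibres of general type, where $n\ge1$. Then either $K_Z+nL_Z$ is pseudo-effective, or~$Z$ is birational over~$\PP^n$ to $W\times\PP^n$ for some variety~$W$ of general type.
\end{theorem}

\subsection{Cutting by a hyperplane}

\begin{lemma}
\label{lcut}
In the setting of Theorem~\ref{tgap}, assume that $K_Z+nL_Z$ is not pseudo-effective.
\begin{enumerate}
\item If $n=1$, then~$Z$ is birational over~$\PP^1$ to a product $B\times\PP^1$.
\item If $n\ge2$ and~$M$ is the inverse image of a general hyperplane, then $K_M+(n-1)L_Z|_M$ is not pseudo-effective.
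\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L_Z$, and let~$\Delta$ be one half of a general member of $|2nL|$. The pair $(Z,\Delta)$ is klt, and $K_Z+\Delta$ is not pseudo-effective. By \cite[Corollary~1.3.3]{BCHM10}, a minimal model program for this pair ends with a Mori fibre space. So there are a normal $\Q$-factorial projective variety~$Z'$, a birational map $\varphi:Z\dashrightarrow Z'$ whose inverse contracts no divisor, and a morphism $h:Z'\to B$ with connected fibres of positive dimension, such that
\begin{equation}
\label{emori}
-(K_{Z'}+nL')\ \text{ is $h$-ample},\qquad\text{where }L'=\varphi_*L.
\end{equation}
We identify an open subset~$Z_0$ of~$Z'$, whose complement has codimension at least~$2$, with an open subset of~$Z$.

A general fibre~$G$ of~$h$ is uniruled~\cite{MM86}, whereas the components of a general fibre of~$f$ are not. Hence~$f$ is not constant on $G\cap Z_0$.

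Suppose that $\dim G=1$. Then~$G$ is a smooth rational curve contained in~$Z_0$, with $K_Z\cdot G=-2$ and $L\cdot G\ge1$. By~\eqref{emori} we have $n=1$ and $L\cdot G=1$. So $(h,f)$ is a birational map onto $B\times\PP^1$, and the lemma holds in this case.

Suppose now that $\dim G\ge2$. A general hyperplane meets $f(G\cap Z_0)$, so its inverse image in~$Z$ has a component~$M$ whose birational transform $M'\subset Z'$ dominates~$B$. The variety~$M$ is smooth. If $n\ge2$, it is the whole inverse image, by Bertini's theorem. Let $\tau:T\to M'$ be the normalization, and $\beta:T\dashrightarrow M$ the natural birational map.

The general fibre of $T\to B$ has positive dimension. Let~$C$ be a general complete intersection curve in one of its components. Such curves cover a dense subset of~$T$. They avoid the singular locus of~$T$ and the indeterminacy locus of~$\beta$, since both have codimension at least~$2$. We claim that
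\begin{equation}
\label{etwo}
\tau^*(K_{Z'}+L')\cdot C\ge K_M\cdot\beta_*C,\qquad \tau^*L'\cdot C\ge L\cdot\beta_*C.
\end{equation}

For the first inequality, note that $L'-M'$ is linearly equivalent to an effective divisor not containing~$M'$. Next, $\tau^*(K_{Z'}+M')-K_T$ is represented by the different, which is effective \cite[Proposition~4.5]{Ko13}. Finally, $K_T-\beta^*K_M$ is effective on the smooth open set where~$\beta$ is defined. None of these three divisors contains~$C$, whence the inequality.

For the second, choose~$e$ with $eL'$ Cartier. The $e$-th powers of the homogeneous coordinates of~$\PP^n$ define sections of $\OO(eL')$ on~$Z_0$, and hence on~$Z'$ by normality. On~$C$ they span a linear system whose moving part has degree $eL\cdot\beta_*C$. This proves~\eqref{etwo}.

Since $\tau(C)$ lies in a fibre of~$h$, we deduce from~\eqref{emori} and~\eqref{etwo} that
$$
\bigl(K_M+(n-1)L\bigr)\cdot\beta_*C\le\tau^*(K_{Z'}+nL')\cdot C<0.
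$$
The curves $\beta(C)$ form a covering family of~$M$, so $K_M+(n-1)L|_M$ is not pseudo-effective. For $n\ge2$ this is~(ii). For $n=1$ it is impossible, because~$M$ is then a component of a general fibre of~$f$.
\end{proof}

\subsection{Proof of Theorem~\ref{tgap}}

Assume that $K_Z+nL_Z$ is not pseudo-effective. For a line~$\ell$ put $Z_\ell=f^{-1}(\ell)$. Applying Lemma~\ref{lcut}(ii) $n-1$ times, we find a line~$\ell_0$ such that $Z_{\ell_0}$ is smooth and irreducible of codimension $n-1$, and $K_{Z_{\ell_0}}+L_Z$ is not pseudo-effective on it. We may assume that~$\ell_0$ contains a point~$t$ above which~$f$ is smooth, and that the components of $W=f^{-1}(t)$ are of general type.

The blow-up of~$Z$ along~$W$ maps to the space $\PP^{n-1}$ of lines through~$t$, with fibres~$Z_\ell$. This morphism is smooth with connected fibres near~$\ell_0$. Let now~$\ell$ be the geometric generic line through~$t$. By semicontinuity, pseudo-effectivity passes from the generic fibre of a smooth family to the special ones. Hence $K_{Z_\ell}+L_Z$ is not pseudo-effective on~$Z_\ell$. The algebraic closure of $\C(\PP^{n-1})$ is isomorphic to~$\C$, so Lemma~\ref{lcut}(i) gives a birational map $Z_\ell\dashrightarrow B\times\ell$ over~$\ell$. We may take~$B$ smooth and projective.

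A divisor contracted by this map is ruled \cite[Theorem~VI.1.2]{Ko96}, so no component of~$W$ is contracted. Consequently~$W$ is irreducible and maps birationally onto $B\times\{t\}$. We obtain a rational map $\rho:Z_\ell\dashrightarrow W$, equal to the identity on~$W$, such that $(\rho,f):Z_\ell\dashrightarrow W\times\ell$ is birational.

This map is unique. Indeed, let~$\rho'$ be another one. The general fibre of~$\rho$ is a rational curve, and~$\rho'$ contracts it because~$W$ is not uniruled. So $\rho'=\alpha\circ\rho$ for some rational self-map~$\alpha$ of~$W$, and restricting to~$W$ gives $\alpha=\mathrm{id}$.

By Galois descent, $\rho$ is defined over $\C(\PP^{n-1})$. It is therefore a rational map $Z\dashrightarrow W$, and $(\rho,f):Z\dashrightarrow W\times\PP^n$ is birational.\qed

\section{Families with hyperbolic fibres}
\label{sfam}

We now prove Theorem~\ref{tfam}, together with the following refinement of its second item.

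\begin{theorem}
\label{tcurve}
Let~$X$ be a smooth projective $k$-variety and $\pi:X\to\PP^n$ a morphism whose generic fibre is a geometrically integral curve of genus at least~$2$. Assume that~$D_X$ has simple normal crossings, and that $L_X\le\mu D_X$ for some $\mu\ge2$. Then every cube of size $H\ge1$ contains $O(H^{\nu(n-1/\mu)+\eps})$ points of~$\EE$.
\end{theorem}

All three proofs are by contradiction and begin in the same way. From a failure of the estimate we obtain a sequence $H_i\to\infty$ and large finite subsets of~$\EE$. Choosing one non-trivial point above each of their elements, we get finite sets $S_i\subset X(k)$, and hence a hyperfinite set $S\subset X(\K)$ on which~$\pi$ is injective. By Lemma~\ref{lexist} we may assume, without changing $\sigma(S)$, that~$S$ is diffuse in a geometrically integral closed subvariety~$X'$ of~$X_\K$.

\begin{lemma}
\label{lred}
Assume that~$X'$ dominates~$\PP^n$. Let~$Z$ be a smooth projective model of~$X'$ on which~$\pi$ induces a morphism~$f$. Then~$f$ has fibres of general type, $f$ is not birational, and $K_Z+nL_Z$ is pseudo-effective.
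\end{lemma}

\begin{proof}
The first assertion holds because~$X_F$ is hyperbolic.

Suppose that~$f$ is birational. Then a dense open subset of~$X'$ is the image of a section~$s$ of~$\pi$ over an open subset of~$\PP^n_\K$. It contains a point $x=(x_i)$ of~$S$. Representing the coefficients of~$s$ by sequences, we obtain, for $\UU$-almost all~$i$, a rational section~$s_i$ over~$k$ with $x_i=s_i(\pi(x_i))$. This is absurd, since~$x_i$ is non-trivial.

Suppose finally that $K_Z+nL_Z$ is not pseudo-effective. The field~$\overline\K$ has the cardinality of the continuum, so it is isomorphic to~$\C$. By Theorem~\ref{tgap}, the variety $Z_{\overline\K}$ is birational over~$\PP^n$ to $W\times\PP^n$, with~$W$ of general type. We have $\dim W>0$ because~$f$ is not birational.

The Galois conjugates of~$W$ are not uniruled, so every conjugate of the projection $Z_{\overline\K}\dashrightarrow W$ contracts the general fibre of this projection. Hence the subfield $\overline\K(W)$ of $\overline\K(Z)$ is stable under $\mathrm{Gal}(\overline\K/\K)$. The projection therefore descends to a dominant rational map from~$Z$ to a geometrically integral $\K$-variety of general type and of positive dimension. Since $Z(\K)$ is dense, this contradicts Proposition~\ref{pdense}.
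\end{proof}

\subsection{Proof of Theorem~\ref{tfam}}

Suppose that item~(i) fails. Then we may arrange that $\sigma(S)>n$, and that the points of $\pi(S_i)$ have height at most~$H_i$. Each of these has a vector of homogeneous coordinates in $\OO(cH_i)^{n+1}$, with~$c$ depending only on~$k$ and the chosen basis \cite[Section~13.4]{Se97}. So we can attach to the points $x\in S$ distinct vectors $v(x)\in\K^{n+1}$ representing $\pi(x)$ and forming a moderate set. By~\eqref{esz}, the variety~$X'$ dominates~$\PP^n$. Let $f:Z\to\PP^n$ be as in Lemma~\ref{lred}, and transport~$S$ to~$Z$.

The blow-up of $\PP^{n+1}$ at the origin of $\Aff^{n+1}$ is a $\PP^1$-bundle over~$\PP^n$. Let $p:Y\to Z$ be its pull-back by~$f$. The natural morphism $Y\to\PP^{n+1}$ has fibres of general type. The bundle~$Y$ has two disjoint sections, namely $L_Y=D_Y$ and the inverse image~$E$ of the origin. We have
$$
K_Y\sim p^*K_Z-L_Y-E,\qquad L_Y\sim p^*L_Z+E.
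$$
Hence
$$
K_Y+D_Y+nL_Y\sim p^*(K_Z+nL_Z)+(n-1)E,
$$
which is pseudo-effective by Lemma~\ref{lred}. Define $S'\subset Y(\K)$ by
$$
S'_i=\bigl\{(x,av(x)):x\in S_i,\ a\in\Z,\ 1\le a\le\log H_i\bigr\}.
$$
An infinite hyperfinite subset of a curve is diffuse, so~$S'$ is diffuse in~$Y$ by Lemma~\ref{lfub}. Its image in $\K^{n+1}$ is moderate. Theorem~\ref{tcount} gives $\sigma(S)=\sigma(S')\le n$, a contradiction.

Suppose next that item~(ii) fails. Then for each~$i$ some cube of size $H_i\ge i$ contains at least $H_i^{\nu n-1/i}$ points of~$\EE$. So $\pi(S)$ is moderate and $\sigma(S)=n$. By~\eqref{esz}, the variety~$X'$ dominates~$\PP^n$. Choose the model~$Z$ of Lemma~\ref{lred} so that~$D_Z$ has simple normal crossings, and let~$\mu$ be the largest multiplicity in~$L_Z$. Then
\begin{equation}
\label{emu}
K_Z+D_Z+\Bigl(n-\frac1\mu\Bigr)L_Z=(K_Z+nL_Z)+\Bigl(D_Z-\frac1\mu L_Z\Bigr)
\end{equation}
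is pseudo-effective. Theorem~\ref{tcount} gives $\sigma(S)\le n-1/\mu$, again a contradiction.\qed

\subsection{Proof of Theorem~\ref{tcurve}}

If the estimate fails, we may arrange that $\pi(S)$ is moderate and $\sigma(S)>n-1/\mu$. By~\eqref{esz}, the variety~$X'$ dominates~$\PP^n$. If $X'=X_\K$, we take $Z=X_\K$ and conclude from~\eqref{emu} as before. Otherwise $f:Z\to\PP^n$ is generically finite, and its degree~$e$ is at least~$2$ by Lemma~\ref{lred}.

Consider the projections
$$
\lambda:\Aff^n\to\Aff^{n-1},\qquad (t_1,\dots,t_n)\mapsto(t_2-a_2t_1,\dots,t_n-a_nt_1).
$$
By Bertini's theorem we can choose $a_2,\dots,a_n\in\Z$ with the following property: for all~$w$ in a dense open subset of $\Aff^{n-1}$, the inverse image in~$Z$ of the closure of the line $\lambda^{-1}(w)$ is a smooth geometrically integral curve, of degree~$e$ over that line. All but a negligible part of~$S$ lies on these curves, and $\lambda(f(S))$ is moderate. Choosing for each~$i$ the curve which contains the most points of~$S_i$, we find one of them, say~$C$, with
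$$
\sigma(S\cap C)\ge\sigma(S)-(n-1)>1/2.
$$
In particular $S\cap C$ is infinite, and so is diffuse in~$C$.

For the morphism $t_1:C\to\PP^1$ we have
$$
\deg\bigl(K_C+D_C+\tfrac12L_C\bigr)\ge-2+1+e/2\ge0.
$$
Theorem~\ref{tcount} gives $\sigma(S\cap C)\le1/2$, a contradiction.\qed

\section{Plane curves and hyperelliptic curves}
\label{sex}

In this section $k=\Q$. It remains to find the rational sections of our families and to check hyperbolicity.

\subsection{Plane curves and hypersurfaces}
\label{ssplane}

Let $N=\binom{q+d}{d}$, and let $X\subset\PP^{N-1}\times\PP^q$ be the universal hypersurface of degree~$d$. It is a projective bundle over~$\PP^q$, so its Chow ring is generated by the two hyperplane classes. Restricting to the generic fibre, we find that
\begin{equation}
\label{eindex}
\text{every zero-cycle on~$X_F$ has degree divisible by~$d$.}
\end{equation}
In particular there are no rational sections, and every rational point of~$X$ is non-trivial.

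All the subvarieties of a very general complex hypersurface are of general type if $d\ge2q$, by Ein~\cite{Ei91}, and if $q\ge6$ and $d\ge2q-2$, by Pacienza~\cite{Pa04}. In these cases~$X_F$ is hyperbolic. Indeed, a subvariety of~$X_\Omega$ is defined over a countable algebraically closed field containing~$F$, and this field can be embedded in~$\C$ so that~$X_F$ becomes very general.

By Theorem~\ref{tfam}(i), the number of primitive forms with coefficients in $[-H,H]$ having a rational zero is $O(H^{N-1+\eps})$. Summing over the content, we get the same bound for all forms. On the other hand, at least $H^{N-1}$ forms vanish at $(1:0:\dots:0)$. This proves Corollary~\ref{chyp}. The case $q=2$ is the first estimate of Theorem~\ref{tmain}.

\subsection{Hyperelliptic curves: end of the proof of Theorem~\ref{tmain}}
\label{sshyp}

In both hyperelliptic families one can solve the affine equation for the constant coefficient. The coordinate ring of the generic affine curve is therefore a localization of a polynomial ring, and is factorial. So every divisor on the generic curve is linearly equivalent to one supported at infinity.

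For the curves~\eqref{eodd} this means that $\Pic(X_F)$ is generated by~$\infty$. Hence~$\infty$ is the only section. The box $|a_j|\le H^j$ has volume $\asymp H^w$, where $w=1+2+\dots+(2g+1)$, and it is covered by $O(H^{w-2g-1})$ cubes of size~$H$. By Theorem~\ref{tfam}(ii) each cube contains $O(H^{2g+1-\delta})$ points of~$\EE$. Thus $\prob_g^{\mathrm{odd}}(H)\ll H^{-\delta}$.

In the even case the leading coefficient is not a square in~$F$, so there is a single point at infinity, of degree~$2$. Every divisor then has even degree, and there are no sections. Put $n=2g+3$, and let~$Q_t$ be the form with coefficients $t_1,\dots,t_n$. Consider the double cover
$$
y^2=t_0\,Q_t(x,z)
$$
of $\PP^n\times\PP^1$. For each $(x:z)$ the linear forms~$t_0$ and $Q_t(x,z)$ in~$t$ are independent. So the branch divisor consists of two smooth components meeting transversally. Along their intersection the cover has the local equation $y^2=uv$, where $u=t_0$.

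Blowing up the singular locus gives a smooth projective variety~$X$. Its two charts have coordinates $(u,y/u)$ and $(v,y/v)$, and in the second one $u=v(y/v)^2$. Hence~$D_X$ has simple normal crossings and $L_X\le2D_X$. Theorem~\ref{tcurve} with $\mu=2$ yields $\prob_g^{\mathrm{even}}(H)\ll H^{-1/2+\eps}$. For the lower bound, observe that $\gg H^{n-1/2}$ forms have a square as leading coefficient, while only $O(H^{n-1})$ forms are inseparable.\qed

\subsection{Points of small degree: proof of Corollary~\ref{clow}}

Let~$\mathcal C$ be the family of smooth plane curves of degree~$d$, or the family~\eqref{eodd}, and let~$g$ be its genus. For $1\le e<g$, let~$X$ be the image of the $e$-th relative symmetric power of~$\mathcal C$ in the relative Picard scheme $\Pic^e$. A closed point of degree~$e$ on a rational fibre of~$\mathcal C$ defines a rational point of~$X$.

In both families the monodromy group is Zariski dense in the symplectic group \cite[Sections~10.1 and~11.4]{KS99}, so the generic Jacobian is geometrically simple. Every proper subvariety of a simple abelian variety is of general type \cite[Theorem~10.9]{Ue75}. Hence~$X_F$ is hyperbolic.

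For plane curves with $d\ge5$ we have $g\ge d$, so we may take any $e<d$. We claim that $X_F(F)$ is empty. An element of it is a Galois-invariant class of effective divisors of degree~$e$. If the class contains only one divisor, that divisor is defined over~$F$, contrary to~\eqref{eindex}. Otherwise, by Max Noether's theorem on the gonality of plane curves, $e=d-1$ and the class is that of a line section minus a point. This point is then defined over~$F$, which again contradicts~\eqref{eindex}. Item~(i) now follows from Theorem~\ref{tfam}(i) as in Subsection~\ref{ssplane}, since there are only $O(H^{N-1})$ singular forms.

For the curves~\eqref{eodd} take $e=g-1$. The generic curve has a rational point, so every $F$-point of $\Pic^{g-1}$ is the class of a divisor defined over~$F$. By Subsection~\ref{sshyp} the only such class is $(g-1)\infty$. Apply Theorem~\ref{tfam}(ii) and cover the box by cubes as before. On all but a proportion $O(H^{-\delta})$ of the curves, every closed point~$P$ of degree $e'<g$ is then linearly equivalent to $e'\infty$. A function whose only pole is at~$\infty$, and has order less than $2g+1$, is a polynomial in~$x$. So either $P=\infty$, or~$P$ is the divisor of zeros of such a polynomial. This proves item~(ii).\qed

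\begin{remark}
We end with what the method leaves open. The implied constants are not effective. For $g=2$, Stoll~\cite{St09} predicts an asymptotic formula of order $H^{-1/2}$ for the average number of rational points, and we only obtain the exponent. Finally, Poonen and Voloch expect density zero whenever $d\ge q+2$. For $d\le2q-3$ every hypersurface contains lines, so Theorem~\ref{tfam} does not apply to the universal family. The proof of Lemma~\ref{lred} then breaks down at its first step, since the points might gather on a subfamily whose fibres are not of general type. To go further one needs to know which such subvarieties of the generic hypersurface are defined over the field of its coefficients.
\end{remark}

\end{document}
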